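\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[NLS with weakly confining potentials]{Condensation and energy cascade for NLS with weakly confining potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider radial solutions of the cubic and the energy-critical nonlinear Schr\"odinger equations on $\R^3$ with a confining potential that grows more slowly than every power. We add a generic smooth nonlinear perturbation, supported in an arbitrarily thin shell. Although the linear spectrum is discrete, we show that every solution bounded in the energy space converges in $L^2$ to the set of standing waves, along a set of times of density one. In particular, standing waves are the only almost periodic solutions.

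In the defocusing case, \emph{every} solution on almost every energy surface transfers a fixed amount of energy to infinitely high modes. Its higher Sobolev norms are then unbounded, even for Schwartz data. The same holds for potentials $\langle x\rangle^\eps$ and perturbations of finite smoothness.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the long-time behaviour of radial solutions to
\begin{equation}\label{nls}
iu_t=-\Delta u+Vu+\kappa_1|u|^2u+\kappa_2|u|^4u+q(|x|,|u|^2)u,\qquad (t,x)\in\R\times\R^3,
\end{equation}
where $\kappa_1,\kappa_2\in\R$. This includes the Gross--Pitaevskii equation and the energy-critical NLS. Throughout, $V\geq0$ is smooth, radial and nondecreasing in $r=|x|$. It tends to infinity, and its derivatives of positive order are bounded. Thus $H=-\Delta+V$ has discrete spectrum. The mass is $M(u)=\|u\|_2^2$, the energy is
$$
E(u)=\int_{\R^3}\Bigl(|\nabla u|^2+V|u|^2+\tfrac{\kappa_1}2|u|^4+\tfrac{\kappa_2}3|u|^6+\int_0^{|u|^2}q(|x|,\rho)\,d\rho\Bigr)dx,
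$$
and the energy space is
$$
\Sigma=\{f\text{ radial}:\ \|f\|_\Sigma^2:=\|\nabla f\|_2^2+\|(1+V)^{1/2}f\|_2^2<\infty\}.
$$

The last term in \eqref{nls} is a nonlinear impurity. Fix any $0<a<b$. Let $\cQ$ be the Fr\'echet space of smooth real functions $q(r,\rho)$ on $\R\times[0,\infty)$ that are bounded with all their derivatives, vanish for $r\notin[a,b]$, and vanish at $\rho=0$.

Killip, Visan and Zhang \cite{KVZ} proved global well-posedness for the radial defocusing energy-critical NLS in a harmonic trap. They expected scattering to fail, which leaves open what trapped solutions do instead. Statistical mechanics predicts that the mass condenses into a standing wave while the excess energy moves to ever higher modes \cite{ZPSY,CJPPR}. We prove this for traps that obey
\begin{equation}\label{slow}
V(r)\lesssim_\eps\langle r\rangle^\eps\quad\text{for every }\eps>0.
\end{equation}

Let $\cX_A$ denote the set of distributional solutions of \eqref{nls} with $\sup_{t\in\R}\|u(t)\|_\Sigma\leq A$, with the topology of $C_{\rm loc}(\R;L^2)$. A \emph{standing wave} is a solution $e^{-i\mu t}\phi$ with $\mu\in\R$ and $\phi\in\Sigma$, possibly zero. We write $\mathcal S_A$ for the set of such $\phi$ with $\|\phi\|_\Sigma\leq A$.

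\begin{theorem}[Rigidity]\label{T:rigid}
Assume \eqref{slow}. There is a dense $G_\delta$ set $\mathcal G\subset\cQ$ such that for all $q\in\mathcal G$ and $A>0$, every probability measure on $\cX_A$ that is invariant under time translation is supported on standing waves. Consequently,
\begin{equation}\label{relax}
\lim_{T\to\infty}\ \sup_{u\in\cX_A}\ \frac1T\int_0^T\operatorname{dist}_{L^2}\bigl(u(t),\mathcal S_A\bigr)\,dt=0,
\end{equation}
and every almost periodic solution in $\cX_A$ is a standing wave.
\end{theorem}

When $\kappa_1,\kappa_2\geq0$, each $u_0\in\Sigma$ gives rise to a global strong solution that conserves mass and energy; see Section~\ref{S:gwp}. Let $\Lambda(M)$ be the set of energies of standing waves of mass $M>0$. We will see that it is closed and has Lebesgue measure zero.

\begin{theorem}[Energy cascade]\label{T:cascade}
Assume \eqref{slow}, $\kappa_1,\kappa_2\geq0$ and $q\in\mathcal G$. Let $0\neq u_0\in\Sigma$ obey
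\begin{equation}\label{nonexc}
E(u_0)\notin\Lambda(M(u_0)).
\end{equation}
Then there are $\delta>0$ and a set $\cT\subset[0,\infty)$ of density one such that
\begin{equation}\label{escape}
\liminf_{\cT\ni t\to\infty}\bigl\|H^{1/2}1_{\{H>L\}}u(t)\bigr\|_2\geq\delta\quad\text{for every }L.
\end{equation}
In particular, $\|H^{s/2}u(t)\|_2\to\infty$ along $\cT$ for every $s>1$. Suppose in addition that
\begin{equation}\label{force}
V^{1-\eta}\lesssim_\eta rV'\lesssim V\quad\text{for large $r$ and every }\eta>0.
\end{equation}
Then also $\sup_{t\geq0}\|u(t)\|_{H^s(\R^3)}=\infty$ for every $s>1$.

Condition \eqref{nonexc} holds on an open dense subset of $\Sigma$, and on an open dense subset of the radial Schwartz class.
\end{theorem}

For example, $V(x)=\exp\sqrt{\log(2+|x|^2)}$ satisfies all of these hypotheses. At low energies the limit can be identified.

\begin{corollary}[Condensation]\label{C:ground}
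Assume \eqref{slow}, $\kappa_2\geq0$, $q\in\mathcal G$ and $\kappa_1+\partial_\rho q>0$. For each $M>0$, the minimum $E_0$ of the energy at mass $M$ is attained at a unique positive function $\phi_M$, and there is $E_1>E_0$ with the following property. Every solution with mass $M$ and energy in $(E_0,E_1)$ obeys \eqref{escape} and
$$
\inf_{\theta\in\R}\|u(t)-e^{i\theta}\phi_M\|_2\to0\quad\text{as }\cT\ni t\to\infty.
$$
\end{corollary}

Faster growth of $V$ can be traded against smoothness of $q$. Let $\cQ^k$ be the completion of $\cQ$ in the $C^k$ norm.

\begin{theorem}[Power-law traps]\label{T:power}
For each sufficiently large $k$ there is $\eps_k>0$ such that the three results above hold with $\cQ$ replaced by $\cQ^k$ and \eqref{slow} replaced by $V\lesssim\langle r\rangle^{\eps_k}$. In particular, they apply to $V=\langle x\rangle^\eps$ with $0<\eps\leq\eps_k$.
\end{theorem}

Our method does not reach the harmonic trap. It also says nothing about $q\equiv0$, although $q$ may be arbitrarily small.

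Let us place these results among earlier work. Global well-posedness of the energy-critical equation on $\R^3$ is due to Bourgain \cite{B99} for radial data and to Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} in general. Quadratic potentials were added in \cite{KVZ}, and the radial assumption there was removed by Jao \cite{Jao}.

Bourgain \cite{B00} asked whether a confined NLS can have orbits that are unbounded in $H^s$. Growth by a large finite factor on $\mathbb T^2$ was obtained in \cite{CKSTT2,GK}. Unbounded orbits under partial confinement were found in \cite{HPTV,HT}. For the harmonic oscillator driven by a time-dependent potential, see \cite{FR,Chabert}. Chen has recently constructed infinite cascades for the half-wave equation on the circle and the cubic NLS on the square torus \cite{Chen1,Chen2}. These works construct particular solutions. Baire category in the initial data was used by Hani \cite{Hani}, and by G\'erard and Grellier \cite{GG} for the Szeg\H{o} equation.

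In confined problems, growing solutions are usually expected to coexist with many invariant tori; see \cite{GT} for the one-dimensional oscillator. We know of no earlier NLS with discrete spectrum for which every solution on an energy surface is shown to cascade. Chatterjee \cite{Chatterjee} proved a statistical form of condensation for the focusing lattice NLS, in a large-volume continuum limit.

Theorem~\ref{T:rigid} resembles soliton resolution, and we borrow from that subject the reduction of asymptotics to a Liouville theorem; see Tao \cite{Tao07,Tao08} and Komech and Komech \cite{KK}. The principle that generic nonlinear perturbations destroy quasi-periodic motion, by coupling it to continuous spectrum, goes back to Sigal \cite{Sigal}. Here there is no continuous spectrum and no mass is radiated.

The proof sets two facts against each other. First, a wave of temporal frequency $L$ spreads over the ball $\{V<L\}$, whose radius exceeds every power of $L$. On average such a wave is therefore very small at any fixed place. It follows that solutions typical for an invariant measure are smooth in time outside the impurity, with bounds that \emph{do not depend on $q$}. Second, suppose $q$ contains a small ripple $K^{-B}\sin(K\rho)$ near some radius at which $|u|$ varies in time. The ripple then emits a wave of frequency about $K$ whose size is only polynomially small. This is incompatible with the first fact. A category argument shows that $|u|$ is independent of time for generic $q$.

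Section~\ref{S:not} collects notation and basic estimates, and Section~\ref{S:mono} contains the monotonicity formula behind most of our bounds. Section~\ref{S:gwp} treats global well-posedness. The two facts above are proved in Sections~\ref{S:reg} and~\ref{S:pert}. Theorem~\ref{T:rigid} is proved in Section~\ref{S:rigid}, and the remaining results in Section~\ref{S:cascade}.

\section{Notation and basic estimates}\label{S:not}

We write $X\lesssim Y$ if $X\leq CY$. Constants may always depend on $V,\kappa_1,\kappa_2,a,b$ and $A$; dependence on $q$ is mentioned where it matters. We set $\delta_hf(t)=f(t+h)-f(t)$.

Put $v=ru$ and $\rho=|u|^2$. Then \eqref{nls} becomes
\begin{equation}\label{veq}
iv_t+v_{rr}-Vv=N_q(r,v):=\bigl(\kappa_1\rho+\kappa_2\rho^2+q(r,\rho)\bigr)v,\qquad r>0.
\end{equation}
For $u\in\cX_A$ we have
\begin{equation}\label{basic}
\int_0^\infty\bigl(|v_r|^2+(1+V)|v|^2\bigr)dr\lesssim1,\qquad |v|\lesssim\min(r^{1/2},1).
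\end{equation}
By the equation, $u_t$ is bounded in $\Sigma^*$. Interpolation then gives
\begin{equation}\label{holder}
\|\delta_hv(t)\|_{L^2_r}\lesssim|h|^{1/2},\qquad\|\delta_hv(t)\|_{L^\infty_r}\lesssim|h|^{1/4}.
\end{equation}
The space $\Sigma$ embeds compactly in $L^2\cap L^5$, so $\cX_A$ is a compact metrizable space. The standing waves form a closed subset of it, because $\mu$ stays bounded when the mass stays away from zero. In particular, $\mathcal S_A$ is compact in $L^2$.

\subsection{Temporal frequencies}
We measure functions of time in one of two Hilbert spaces $\cH$. The first is $L^2(\R_t)$. The second is $L^2(\PP)$, where $\PP$ is a translation-invariant probability measure on $\cX_A$; a process such as $v(\cdot,r)$ is then identified with its value at $t=0$. In both cases time translation is a unitary group $e^{-it\Omega}$, and $\Omega=i\partial_t$ is self-adjoint. Norms without subscripts are those of $\cH$.

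Fix $\vartheta\in C_c^\infty(-2,2)$ with $0\leq\vartheta\leq1$ and $\vartheta=1$ on $[-1,1]$. Define
$$
Q_{\leq L}=\vartheta(\Omega/L),\qquad Q_{>L}=1-Q_{\leq L}.
$$
The operator $Q_{\leq L}$ is convolution in time with a kernel whose $L^1$ norm does not depend on $L$.

\begin{lemma}\label{L:chain}
Let $\chi\in C_c^\infty(\R)$ if $\cH=L^2(\R)$, and $\chi\equiv1$ if $\cH=L^2(\PP)$. Let $z\in\cH$ obey $|z|\leq\beta$. Suppose $|D^jF|\leq\gamma\beta^{1-j}$ for $0\leq j\leq m$ on the disc of radius $C\beta$, with $C$ a large absolute constant and $m\geq1$. Then for $1\leq L'\leq L$,
$$
\|Q_{>L}(\chi F(z))\|\lesssim_{\chi,m}\gamma\|Q_{>L'}z\|+\gamma\beta(L'/L)^m.
$$
\end{lemma}

\begin{proof}
Let $z_1=Q_{\leq L'}z$, so that $|\partial_t^jz_1|\lesssim\beta(L')^j$. Then $|F(z)-F(z_1)|\lesssim\gamma|Q_{>L'}z|$, while
$$
\|Q_{>L}(\chi F(z_1))\|\leq L^{-m}\|\partial_t^m(\chi F(z_1))\|\lesssim\gamma\beta(L'/L)^m.\qedhere
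$$
\end{proof}

\section{Monotonicity formulae}\label{S:mono}

\subsection{Local conservation laws}
Let $j=\Im(\bar vv_r)$. In the sense of distributions on $r>0$,
\begin{align}
\partial_t|v|^2&=-2\partial_rj,\label{mass}\\
\partial_tj&=\partial_r\bigl(\tfrac12\partial_r^2|v|^2-2|v_r|^2\bigr)-|v|^2\partial_r\bigl(V+\kappa_1\rho+\kappa_2\rho^2+q(r,\rho)\bigr).\label{mom}
\end{align}

\subsection{An estimate from the outside in}
We now treat $r$ as the evolution variable. The functional below is of the type Kato \cite{Kato} used to exclude positive eigenvalues. Let $\Pi_n=1_{\{|\Omega|\leq n\}}$. In the next lemma the equation is required to hold after applying each $\Pi_n$, and $\|w'(r_1)\|$ stands for $\sup_n\|(\Pi_nw)'(r_1)\|$.

\begin{lemma}\label{L:ode}
Let $L\geq1$ and let $U:[r_0,r_1]\to[0,L/2]$ be smooth and nondecreasing. Suppose $w\in C([r_0,r_1];\cH)$ takes values in the spectral subspace $\{|\Omega|\geq L\}$ and
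$$
w''+(\Omega-U)w=f\in L^1([r_0,r_1];\cH).
$$
Then for $r_0\leq r\leq r_1$, with an absolute constant,
$$
\|w(r)\|\lesssim\|w(r_1)\|+L^{-\frac12}\|w'(r_1)\|+e^{-\sqrt L(r-r_0)}\|w(r_0)\|+L^{-\frac12}\int_{r_0}^{r_1}\|f\|.
$$
\end{lemma}

\begin{proof}
We may assume that $w=\Pi_nw$ and treat the two signs of $\Omega$ separately.

If $\Omega\geq L$, put $S=\Omega-U\geq L/2$ and $e=\|w\|^2+\|S^{-1/2}w'\|^2$. Then
$$
e'=U'\|S^{-1}w'\|^2+2\Re\langle S^{-1}f,w'\rangle\geq-2(2/L)^{1/2}\|f\|\sqrt e.
$$
Integrating from $r$ to $r_1$ gives the claim.

If $\Omega\leq-L$, then $y=\|w\|$ obeys $y''\geq Ly-\|f\|$ in distributions. The maximum principle gives
$$
y(r)\leq e^{-\sqrt L(r-r_0)}y(r_0)+y(r_1)+\frac1{2\sqrt L}\int_{r_0}^{r_1}e^{-\sqrt L|r-r'|}\|f(r')\|\,dr'.\qedhere
$$
\end{proof}

\section{Global well-posedness}\label{S:gwp}

This section is not needed for Theorem~\ref{T:rigid}. We begin with local smoothing away from the origin.

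\begin{lemma}\label{L:smooth}
Let $u\in L^\infty(I;\Sigma)$ solve \eqref{nls} on an open interval $I$. Then $u\in L^2_tH^{3/2}_x$ locally on $I\times(\R^3\setminus\{0\})$.
\end{lemma}

\begin{proof}
Take $\cH=L^2(\R)$ and $\chi\in C_c^\infty(I)$. For dyadic $L$, put $Q_L=Q_{\leq2L}-Q_{\leq L}$ and $w=Q_L(\chi v)$. Since $L^2_t\Sigma\cap H^1_t\Sigma^*\subset H^{1/2}_tL^2_x$, the numbers
$$
c_L=L^{1/2}\|w\|_{L^2_{t,r}}+L^{1/2}\|Q_L(\chi'v)\|_{L^2_{t,r}}+\|w_r\|_{L^2_{t,r}}
$$
are square summable. Choose $r_1\in[\sqrt L,2\sqrt L]$ with $\|w(r_1)\|+L^{-1/2}\|w'(r_1)\|\lesssim L^{-3/4}c_L$.

Fix $r_0>0$. By Cauchy--Schwarz, $\int_{r_0}^{r_1}\|Q_L(\chi'v)\|\lesssim L^{-1/4}c_L$. For $r\geq r_0$ we have $|\delta_hN_q|\lesssim r^{-2}|\delta_hv|$, so \eqref{holder} gives $\int_{r_0}^{r_1}\|Q_L(\chi N_q)\|\lesssim L^{-1/2}$. For large $L$, Lemma~\ref{L:ode} now yields
$$
\|w(r)\|\lesssim L^{-3/4}c_L+L^{-1},\qquad 2r_0\leq r\leq r_1.
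$$
Thus $v\in H^{3/4}_tL^2_r$ locally. After localizing we also have $(i\partial_t+\partial_r^2)v\in L^2$. The claim follows from $|\xi|^{3/2}\leq|\omega|^{3/4}+|\omega-\xi^2|^{3/4}$.
\end{proof}

\begin{proposition}\label{P:gwp}
If $\kappa_1,\kappa_2\geq0$, then each $u_0\in\Sigma$ gives rise to a global solution $u\in C(\R;\Sigma)$, unique in the Strichartz class. It conserves mass and energy and lies in some $\cX_A$.
\end{proposition}

\begin{proof}
The group $e^{-itH}$ obeys the usual dispersive estimate for short times \cite{Fuji}, and hence local-in-time Strichartz estimates \cite{KT}. The commutators of $H$ with $\nabla$ and $(1+V)^{1/2}$ are differential operators of order at most one with bounded coefficients. So the standard local theory applies, as in \cite{Caz} and \cite[\S4]{KVZ}. It gives a maximal solution that conserves mass and energy, and is therefore bounded in $\Sigma$. If its lifespan ends at $T<\infty$, then its $L^{10}_{t,x}$ norm near $T$ is infinite.

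Suppose this happens. The usual compactness method continues $u$ beyond $T$ as a weak solution bounded in $\Sigma$, so Lemma~\ref{L:smooth} applies up to time $T$. Let $\zeta\in C_c^\infty(\R^3)$ be radial and equal to one near the origin. By \eqref{basic}, it suffices to bound $z=\zeta u$ in $L^{10}_{t,x}$. We have
$$
iz_t+\Delta z=\kappa_2|z|^4z+\kappa_1|z|^2z+f,
$$
where $f\in L^2_tH^{1/2}_x$ is supported in a fixed ball.

Let $I=[T-\tau,T')$ with $T'<T$, and set $\|z\|_X=\|\nabla z\|_{L^{10}_tL^{30/13}_x(I\times\R^3)}$. This norm controls $L^{10}_{t,x}$. Let $y$ solve $iy_t+\Delta y=f$ with $y(T-\tau)=0$. Local smoothing \cite{CS}, Strichartz estimates and the Christ--Kiselev lemma \cite{CK} give
$$
\|y\|_{L^\infty_tH^1_x}+\|y\|_X\lesssim\|f\|_{L^2_tH^{1/2}_x([T-\tau,T])}\to0\quad\text{as }\tau\to0.
$$
The function $z-y$ is bounded in $\dot H^1$. It solves $iw_t+\Delta w=\kappa_2|w|^4w$ up to an error $e$ with
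$$
\|\nabla e\|_{L^2_tL^{6/5}_x}\lesssim\|y\|_X(\|z\|_X+\|y\|_X)^4+\tau^{1/5}\|z\|_X^3.
$$
By the global bound and the stability lemma of \cite{CKSTT}, an approximate solution with sufficiently small error has bounded $X$ norm. Both the threshold and the bound depend only on its $L^\infty_t\dot H^1_x$ norm. For small $\tau$, a continuity argument in $T'$ therefore bounds $\|z\|_X$ uniformly. This is a contradiction.
\end{proof}

\section{Regularity of typical solutions}\label{S:reg}

In this section $\PP$ is a translation-invariant probability measure on $\cX_A$.

\subsection{Away from the origin}

\begin{proposition}\label{P:ext}
Let $\cH=L^2(\PP)$ and $p\geq1$. Locally uniformly in $r>0$,
$$
\|Q_{>L}v(r)\|\lesssim_pL^{-p}.
$$
For $r\in[b+1,b+3]$, the constant is independent of $q$ and $\PP$.
\end{proposition}

\begin{proof}
We may assume that $p$ is an integer and $L$ is large. By \eqref{basic}, there is $r_1\in[L^{2p},2L^{2p}]$ with $\|v(r_1)\|+\|v_r(r_1)\|\lesssim L^{-p}$. By \eqref{slow},
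\begin{equation}\label{useslow}
V(r_1)\leq\tfrac12L^{1/2}.
\end{equation}
Put $J=4p$ and $L_i=L^{1-i/(2J)}$ for $0\leq i\leq J$. Fix radii $s_0>s_1>\dots>s_J>0$ and let
$$
d_i=\sup_{s_i\leq r\leq r_1}\|Q_{>L_i}v(r)\|.
$$
For $r\geq s_J$, Lemma~\ref{L:chain} applies to $N_q(r,\cdot)$ with $\beta\simeq1$ and $\gamma\simeq r^{-2}$. We take $m=2Jp$ there and use Lemma~\ref{L:ode} on $[s_{i+1},r_1]$ with $U=V$. Since $L_i\geq L^{1/2}$ and $r^{-2}$ is integrable, we obtain
$$
d_i\lesssim L^{-p}+L^{-1/4}d_{i+1}.
$$
As $d_J\lesssim1$, this gives $d_0\lesssim L^{-p}$. If we choose $s_0=b+1$ and $s_J=b$, then $q$ does not enter the argument.
\end{proof}

From now on, $c=b+2$.

\begin{corollary}\label{C:ext}
There are constants $C_j=C_j(A)$, independent of $q$ and $\PP$, with the following property. For $\PP$-almost every solution, $v$ is smooth on $\R\times(0,\infty)$, and for each bounded interval $I$ there is $n$ such that
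\begin{equation}\label{cauchy}
\|v(\cdot,c)\|_{C^j(I)}+\|v_r(\cdot,c)\|_{C^j(I)}\leq nC_j\quad\text{for all }j\geq0.
\end{equation}
\end{corollary}

\begin{proof}
It suffices to consider unit intervals $I$. By Proposition~\ref{P:ext}, the random variable
$$
Y_j=\int_{b+1}^{b+3}\|v(\cdot,r)\|_{H^j(I)}^2\,dr
$$
has expectation at most some $B_j$ that is independent of $q$ and $\PP$. Hence $Y=\sum_j2^{-j}Y_j/B_j$ is almost surely finite.

Since $v$ is bounded, Moser's inequality gives $\|N_q(r,v)\|_{H^j(I)}\lesssim_j\|v\|_{H^j(I)}$ for $r\geq b$, with no dependence on $q$. By \eqref{veq}, the norm of $v$ in $H^2([b+1,b+3];H^j(I))$ is then $O_j(\sqrt Y)$. Sobolev embedding gives \eqref{cauchy}. The same argument applies on every compact range of radii, with constants depending on $q$. Differentiating \eqref{veq} in $r$ then gives smoothness.
\end{proof}

\subsection{Near the origin}
For the quintic term, the bound $|v|\lesssim r^{1/2}$ is critical. We only need to improve it on a dense open set of times, and this requires no sign condition.

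\begin{lemma}\label{L:origin}
Let $u\in\cX_A$ with $v\in C^3(\R\times(0,\infty))$. Then every time interval contains a subinterval on which $|v|\lesssim r^{3/4}$.
\end{lemma}

\begin{proof}
The map $t\mapsto v_r(t)\in L^2$ is weakly continuous, so its norm is lower semicontinuous. By Baire's theorem the norm is continuous at some interior point $t_0$ of the given interval, and there the map is strongly continuous. Given $\eps>0$, we can therefore find $\tau<a$ such that $|v|\leq\eps r^{1/2}$ for $|t-t_0|\leq2\tau$ and $r\leq\tau$.

Let $\zeta(t,r)$ be a product of smooth cutoffs, supported in $|t-t_0|<\tau$, $r<\tau$ and equal to one near $(t_0,0)$. Let $w$ be either $\zeta v$ or $h^{-1/2}\zeta\delta_hv$, with $0<h<\tau$. After decreasing $\tau$, we have
$$
|iw_t+w_{rr}|\leq C\eps r^{-2}|w|+f,\qquad\|f\|_{L^1_rL^2_t}\lesssim1,
$$
uniformly in $h$. Here we used \eqref{holder} for the term containing $\zeta_t$, and the regularity of $v$ for the terms containing $\zeta_r$ and $\zeta_{rr}$.

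Take the Fourier transform in time. Put $k=\sqrt\omega$ with $\Im k\geq0$, and let $r_<$ and $r_>$ be the smaller and larger of $r,r'$. The operator $\partial_r^2+\omega$ has the Dirichlet Green's function $-k^{-1}\sin(kr_<)e^{ikr_>}$, which is bounded by $r_<$. Since $w$ vanishes at $r=0$ and has compact support, $y(r)=\|w(\cdot,r)\|_{L^2_t}$ obeys
$$
y(r)\leq C\eps\int_0^\tau\min(r,r')\frac{y(r')}{(r')^2}\,dr'+C'r.
$$
For $0<\alpha<1$, the integral operator maps $r^\alpha$ to $O_\alpha(r^\alpha)$. We know that $y\lesssim_hr^{1/2}$. For small $\eps$, iteration gives $y\lesssim r^{7/8}$, uniformly in $h$.

For $t$ near $t_0$ and small $r$, let $v_h$ be the average of $v(\cdot,r)$ over $[t,t+h]$. By Cauchy--Schwarz, $|v_{h_0}|\lesssim r^{7/8}$ for a fixed small $h_0$, and $|v_{2h}-v_h|\lesssim r^{7/8}$ for $h\leq h_0$. Moreover, $|v-v_h|\lesssim h^{1/4}$ by \eqref{holder}. Summing dyadically down to $h\simeq r^4$ gives $|v|\lesssim r^{7/8}\log(1/r)$.
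\end{proof}

\section{A perturbative result}\label{S:pert}

In this section $\cH=L^2(\R)$. Fix $A$, an integer $n$, and an interval $I=[-2\tau,2\tau]$. We consider solutions on $I\times(0,c]$ of
\begin{equation}\label{forced}
iv_t+v_{rr}=Vv+N_q(r,v)+f,\qquad\|f\|_*:=\int_0^c\|f(\cdot,r)\|_{L^2(I)}\,dr<\infty.
\end{equation}
We call such a solution \emph{regular} if it obeys \eqref{cauchy} and
$$
|v|\leq nr^{3/4},\qquad\sup_{t\in I}\|v_r(t)\|_{L^2(0,c)}\leq n.
$$
The trace $v_r(\cdot,c)$ makes sense as a distribution because of the equation.

\begin{lemma}\label{L:interior}
Let $v$ be a regular solution of \eqref{forced} and let $\chi$ be smooth and supported in the interior of $I$. Put $G_\chi=i\chi'v+\chi(Vv+N_q(r,v))$. For every integer $p\geq1$ and $L\geq4$,
\begin{align}
\sup_{0<r\leq c}\|Q_{>L}(\chi v)(r)\|&\lesssim L^{-p}+L^{-1/4}\|f\|_*,\label{int1}\\
\int_0^c\|Q_{>L}G_\chi\|\,dr&\lesssim L^{-p}+L^{-1/9}\|f\|_*.\label{int2}
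\end{align}
The constants are independent of $v$ and $f$. They depend on $q$ only through a bound for $\|q\|_{C^{m(p)}}$, where $m(p)$ depends only on $p$.
\end{lemma}

\begin{proof}
Write $d(\chi,L)$ and $g(\chi,L)$ for the two left-hand sides. We have $(i\partial_t+\partial_r^2)(\chi v)=G_\chi+\chi f$. Lemma~\ref{L:ode} on $[0,c]$ with $U=0$, together with \eqref{cauchy}, gives for every $m$
\begin{equation}\label{rec1}
d(\chi,L)\lesssim L^{-m}+L^{-1/2}\bigl(g(\chi,L)+\|f\|_*\bigr).
\end{equation}
Let $\tilde\chi$ be another cutoff, equal to one near the support of $\chi$. We apply Lemma~\ref{L:chain} to $z=\tilde\chi v$, with $\beta\simeq r^{3/4}$ and $\gamma\simeq r^{-1}$, and integrate over $r\geq L^{-2m}$. For smaller $r$ we use $\|G_\chi\|\lesssim r^{-1/4}$. The result is
\begin{equation}\label{rec2}
g(\chi,L)\lesssim(\log L)\,d(\tilde\chi,L')+(L'/L)^m.
\end{equation}

Take $J=5p$, $m=2Jp$, $L_i=L^{1-i/(2J)}$, and nested cutoffs $\chi_0=\chi,\chi_1,\dots,\chi_J$. By \eqref{rec1} and \eqref{rec2}, the numbers $d_i=d(\chi_i,L_i)$ obey
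$$
d_i\lesssim L^{-p}+L^{-1/4}\|f\|_*+L^{-1/5}d_{i+1}.
$$
Since $d_J\lesssim1$, this proves \eqref{int1}. To get \eqref{int2}, use \eqref{rec2} with $L'=L^{1/2}$, and \eqref{int1} with exponent $2p+1$.
\end{proof}

For $r_0\in(a,b)$, let $\mathcal B=\mathcal B(A,n,\tau,r_0)$ be the set of $q\in\cQ$ for which \eqref{forced} with $f=0$ has a regular solution such that
\begin{equation}\label{nonaffine}
|\rho(\tau,r_0)-2\rho(0,r_0)+\rho(-\tau,r_0)|\geq1/n.
\end{equation}

\begin{proposition}\label{P:baire}
The set $\mathcal B$ is closed and has empty interior.
\end{proposition}

\begin{proof}
Suppose $q_i\in\mathcal B$ converge. The corresponding solutions are bounded in $L^\infty_tH^1_r$, and their time derivatives are bounded in $L^\infty_tH^{-1}_r$. Hence a subsequence converges uniformly. By the equation, the traces $v_r(\cdot,c)$ converge as distributions. All the defining conditions pass to the limit, so $\mathcal B$ is closed.

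Suppose $q$ is an interior point. Then for some $k\geq m(5)$, the set $\mathcal B$ contains all elements of $\cQ$ that are close to $q$ in $C^k$. Fix $W\in C_c^\infty(-1,1)$ with $W\geq0$ and $\int W=1$. For large $K$ put
$$
q_K=q+\eps_KW_K(r)\sin(K\rho),\qquad W_K(r)=K^4W\bigl(K^4(r-r_0)\bigr),\qquad\eps_K=K^{-4k-5}.
$$
Then $\|q_K-q\|_{C^k}\to0$, so $q_K\in\mathcal B$. Let $v_K$ be a corresponding regular solution, and let $\varphi_K(t)=r_0^{-2}|v_K(t,r_0)|^2$.

\smallskip
\emph{Step 1: choice of a time interval.} Apply \eqref{int1} with $q_K$, $f=0$ and $p=5$. It shows that $v_K(\cdot,r_0)$ is bounded in $C^3([-\tau,\tau])$. Along a subsequence, $\varphi_K$ converges in $C^2$, and by \eqref{nonaffine} the limit is not affine. Hence there are a fixed open interval $I_0\subset(-\tau,\tau)$ and a constant $D$ such that for large $K$,
\begin{equation}\label{phase}
2/D\leq|\varphi_K'|\leq D/2,\qquad|\varphi_K''|\geq1/D\qquad\text{on }I_0.
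\end{equation}
The lower bound on $|\varphi_K'|$ also gives $|v_K(t,r_0)|\gtrsim1$ on $I_0$. Fix a nonzero $\chi\in C_c^\infty(I_0)$ and set
$$
\alpha(t)=\chi(t)v_K(t,r_0)\sin(K\varphi_K(t)),\qquad Z=[K/D,DK].
$$
We write $\hat\alpha(\omega)=\int e^{i\omega t}\alpha(t)\,dt$.

\smallskip
\emph{Step 2: the emitted wave is small.} We claim that
\begin{equation}\label{small}
\|\sin(\sqrt\omega\,r_0)\hat\alpha(\omega)\|_{L^2(Z)}\to0.
\end{equation}
Regard $v_K$ as a solution of \eqref{forced} with the \emph{unperturbed} $q$ and the forcing term
$$
f=\eps_KW_K(r)\sin\bigl(Kr^{-2}|v_K|^2\bigr)v_K,\qquad\|f\|_*\lesssim\eps_K.
$$
Let $w=\chi v_K$, so that $\hat w_{rr}+\omega\hat w=\widehat{G_\chi}+\widehat{\chi f}$. Multiply by $\sin(\sqrt\omega\,r)$ and integrate by parts. Since $\hat w$ vanishes at $r=0$,
$$
\int_0^c\sin(\sqrt\omega\,r)\bigl(\widehat{G_\chi}+\widehat{\chi f}\bigr)dr=\hat w_r(\omega,c)\sin(\sqrt\omega\,c)-\sqrt\omega\,\hat w(\omega,c)\cos(\sqrt\omega\,c).
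$$
We take norms in $L^2(Z)$. By \eqref{cauchy}, the right-hand side is smaller than every power of $K$. By \eqref{int2} with $L=K/(2D)$ and $p=4k+6$, the term containing $G_\chi$ is $o(\eps_K)$.

Finally, $v_K$ is uniformly $\frac12$-H\"older in $r$, and $|r-r_0|\leq K^{-4}$ on the support of $W_K$. Hence $\chi f=\eps_KW_K\bigl(\alpha+O(K^{-1}|\chi|)\bigr)$. The term containing $f$ is therefore $\eps_K\sin(\sqrt\omega\,r_0)\hat\alpha$, up to an error $O(\eps_K/K)$ in $L^2(Z)$. Dividing by $\eps_K$ proves \eqref{small}.

\smallskip
\emph{Step 3: the emitted wave is not small.} Write $2i\alpha=\alpha_+-\alpha_-$, where $\alpha_\pm=\chi v_K(\cdot,r_0)e^{\pm iK\varphi_K}$. Let $\sigma$ be the sign opposite to that of $\varphi_K'$. By \eqref{phase} and one integration by parts,
$$
|\hat\alpha_\sigma(\omega)|\lesssim(K+|\omega|)^{-1}\ \text{ off }Z,\qquad|\hat\alpha_{-\sigma}(\omega)|\lesssim K^{-1}\ \text{ on }Z.
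$$
Plancherel's theorem then gives $\|\hat\alpha\|_{L^2(Z)}\gtrsim1$.

On the other hand, \eqref{phase} and van der Corput's lemma give $|\hat\alpha|\lesssim K^{-1/2}$. The set of $\omega\in Z$ with $|\sin(\sqrt\omega\,r_0)|\leq\eta$ has measure $O(\eta K)$, so it contributes $O(\eta)$ to $\int|\hat\alpha|^2$. For $\eta$ small and fixed, this contradicts \eqref{small}.
\end{proof}

\section{Rigidity}\label{S:rigid}

Let $\mathcal G$ be the complement of the union of the sets $\mathcal B(A,n,\tau,r_0)$, over positive integers $A,n$, rational $\tau>0$ and rational $r_0\in(a,b)$. By Proposition~\ref{P:baire} and Baire's theorem, it is a dense $G_\delta$ subset of $\cQ$.

\begin{lemma}\label{L:static}
Let $u\in\cX_A$ with $v\in C^3(\R\times(0,\infty))$. If $|v|$ is independent of $t$ for $a<r<b$, then $u$ is a standing wave.
\end{lemma}

\begin{proof}
We first find $\mu\in\R$ and an open interval $J$ such that $v(t,r)=e^{-i\mu t}v(0,r)$ on $\R\times J$. This is trivial if $v$ vanishes on the shell. Otherwise choose $J\subset(a,b)$ on which $|v|>0$, and write $v=|v|e^{i\theta}$ there.

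By \eqref{mass}, $j=|v|^2\theta_r$ depends only on $t$. The real part of \eqref{veq} says that $\theta_t+\theta_r^2$ depends only on $r$. Differentiate this relation in $r$ at a fixed point of $J$. We obtain $j'=c_1+c_2j^2$ with constants $c_1,c_2$, so $j$ is monotone on $\R$. But $2j=\partial_t\int_r^\infty|v|^2$ has a bounded primitive. Hence $j\equiv0$. Thus $\theta$ is independent of $r$, and $\theta_t$ is a constant $-\mu$.

Now fix $h$ and put $w=\langle t\rangle^{-1}\bigl(v(t+h)-e^{-i\mu h}v(t)\bigr)$ and $P=i\partial_t+\partial_r^2$. Then $w=0$ on $\R\times J$. On every compact range of positive radii, we have $w,w_r\in L^2_{t,r}$ and $|Pw|\lesssim|w|$.

For real $\lambda$, the symbol of $e^{\lambda r}Pe^{-\lambda r}$ has imaginary part $-2\lambda\xi$. By Plancherel and Poincar\'e,
$$
|\lambda|\,\|e^{\lambda r}z\|_{L^2_{t,r}}\lesssim\|e^{\lambda r}Pz\|_{L^2_{t,r}}
$$
for all $z$ supported in a fixed bounded range of radii. Given $R>\sup J$, let $\zeta(r)$ rise from zero to one within $J$, equal one from there up to $R$, and vanish beyond $R+1$. Take $z=\zeta w$ and let $\lambda\to-\infty$. The term $\zeta Pw$ is absorbed, and the commutator contributes $O(e^{\lambda R})$. Hence $w=0$ between $J$ and $R$. The same argument with $\lambda\to+\infty$ works to the left of $J$. So $w\equiv0$ for every $h$.
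\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:rigid}]
We may assume that $A$ is an integer. Let $q\in\mathcal G$, let $\PP$ be invariant, and take a solution for which the conclusions of Corollary~\ref{C:ext} hold.

By Lemma~\ref{L:origin}, there is a dense set of times $t_0$ with the following property. For all small $\tau$ and all large $n$, the translate $v(t_0+\cdot)$ is regular in the sense of Section~\ref{S:pert}. As $q\in\mathcal G$, the second difference in \eqref{nonaffine} must then vanish for all small rational $\tau$ and all rational $r_0\in(a,b)$. By continuity, $\partial_t^2\rho=0$ on $\R\times(a,b)$. Since $\rho$ is bounded there, it is independent of time. By Lemma~\ref{L:static}, $u$ is a standing wave.

To prove \eqref{relax}, let $u_i\in\cX_A$ and $T_i\to\infty$. Let $\PP_i$ be the law of $u_i(t+\cdot)$ when $t$ is uniformly distributed in $[0,T_i]$. As $\cX_A$ is compact, every subsequence has a weak limit point, and that limit is invariant. The continuous function $u\mapsto\operatorname{dist}_{L^2}(u(0),\mathcal S_A)$ vanishes on its support. This gives \eqref{relax}.

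Finally, the hull of an almost periodic solution carries an invariant measure of full support. So such a solution is a standing wave.
\end{proof}

\section{Energy cascade in the defocusing case}\label{S:cascade}

Until the last subsection, $\kappa_1,\kappa_2\geq0$.

\subsection{Escape of energy}

\begin{lemma}\label{L:sard}
A sequence of standing wave profiles with bounded energy, whose masses converge to some $M>0$, has a subsequence converging in $\Sigma$ to a standing wave profile. The set $\Lambda(M)$ is closed and has measure zero.
\end{lemma}

\begin{proof}
Such a sequence $\phi_i$ is bounded in $\Sigma$, and its frequencies are bounded. A subsequence converges weakly in $\Sigma$, and strongly in $L^2\cap L^4$, to a profile $\phi$. Pairing each equation with its solution gives
$$
\|H^{1/2}\phi_i\|_2^2+\kappa_2\|\phi_i\|_6^6\to\|H^{1/2}\phi\|_2^2+\kappa_2\|\phi\|_6^6.
$$
Both terms are weakly lower semicontinuous, so the convergence is strong. In particular, $\Lambda(M)$ is closed.

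The set $\Lambda(M)$ consists of the critical values of the smooth function $E$ on the manifold $\{\phi\in\Sigma:\|\phi\|_2^2=M\}$. At a critical point, the Hessian differs from a multiple of the inner product of $\Sigma$ by a zero-order form with coefficients in $L^{3/2}+L^\infty$. That form is compact, so the Hessian is Fredholm. By Lyapunov--Schmidt reduction, all nearby critical points lie on a smooth finite-dimensional submanifold. Sard's theorem and separability finish the proof.
\end{proof}

The lemma shows that \eqref{nonexc} is an open condition in $\Sigma$. For $u_0\neq0$, the energy of $e^{i\lambda\langle x\rangle}u_0$ is a nonconstant quadratic polynomial in $\lambda$, while its mass is constant. So these data obey \eqref{nonexc} for almost every $\lambda$. This proves the last assertion of Theorem~\ref{T:cascade}.

\begin{proof}[Proof of \eqref{escape}]
By \eqref{relax}, there is a set $\cT$ of density one along which $\operatorname{dist}_{L^2}(u(t),\mathcal S_A)\to0$. Suppose that for some $\delta$ and $L$ there are times $\cT\ni t_i\to\infty$ with $\|H^{1/2}1_{\{H>L\}}u(t_i)\|_2<\delta$. A subsequence of $u(t_i)$ converges in $L^2$ to some $\phi\in\mathcal S_A$, and $M(\phi)=M(u_0)$.

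The projections onto $\{H\leq L\}$ converge in $\Sigma$, so $\limsup\|u(t_i)-\phi\|_\Sigma\lesssim\delta$. Therefore $|E(u_0)-E(\phi)|\lesssim\delta$, with a constant independent of $L$. Since $\Lambda(M(u_0))$ is closed, this contradicts \eqref{nonexc} when $\delta$ is small.
\end{proof}

\subsection{Growth of derivatives}
The escaping energy could conceivably be stored entirely as potential energy, with derivatives remaining bounded. The next lemma excludes this. Together with \eqref{escape}, it completes the proof of Theorem~\ref{T:cascade}.

\begin{lemma}
Assume \eqref{force}. If $u\in\cX_A$ and $\sup_{t\geq0}\|u(t)\|_{H^s}<\infty$ for some $s>1$, then $\{u(t):t\geq0\}$ is precompact in $\Sigma$.
\end{lemma}

\begin{proof}
Let $R$ be large, and put $U=V(R)$ and $\nu=1-1/s$. By \eqref{force}, $V\simeq U$ for $r\simeq R$. From \eqref{basic} and interpolation with $H^s$,
$$
\int_{R/2}^{4R}|v|^2\,dr\lesssim U^{-1},\qquad\int_{R/2}^{4R}|v_r|^2\,dr\lesssim U^{-\nu}.
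$$
Fix $0\leq\zeta\in C_c^\infty(\frac12,4)$ equal to one on $[1,2]$. Let
$$
y(t)=\int\zeta(r/R)|v|^2\,dr,\qquad z(t)=\int\zeta(r/R)\,j\,dr.
$$
The nonlinear terms in \eqref{mom} contribute $O(R^{-2})$ to $z'$. Hence \eqref{mass}, \eqref{mom} and \eqref{force} with $\eta=\nu/2$ give
$$
|z|+R|y'|\lesssim U^{-(1+\nu)/2},\qquad Rz'\leq-c_0U^{1-\nu/2}y+CU^{-\nu}
$$
for some $c_0>0$.

Suppose $y(t_0)=y_0>0$ with $t_0\geq0$. By the first bound, $y\geq y_0/2$ on an interval $[t_0,t_0+\tau]$ with $\tau\simeq y_0RU^{(1+\nu)/2}$. Averaging the second bound over this interval, we find
$$
U^{1-\nu/2}y_0\lesssim U^{-\nu}+y_0^{-1}U^{-1-\nu}.
$$
Thus $Uy_0\lesssim U^{-\nu/4}$. In other words,
$$
\sup_{t\geq0}\int_{R\leq|x|\leq2R}V|u|^2\,dx\lesssim V(R)^{-\nu/4}.
$$
By \eqref{force}, $V$ grows faster than every power of $\log r$. The right-hand side is therefore summable over dyadic $R$, and the potential energy is uniformly tight. Combined with the $H^s$ bound, this gives precompactness.
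\end{proof}

\subsection{Convergence to the ground state}

\begin{proof}[Proof of Corollary~\ref{C:ground}]
For a standing wave profile $\phi$ of mass $M$, let
$$
H_\phi=H+\kappa_1|\phi|^2+\kappa_2|\phi|^4+q(r,|\phi|^2).
$$
By hypothesis, the nonlinear part of the energy is strictly convex in $\rho$. Hence for every $\psi$ of mass $M$,
$$
E(\psi)-E(\phi)\geq\langle H_\phi\psi,\psi\rangle-\langle H_\phi\phi,\phi\rangle,
$$
with equality only if $|\psi|=|\phi|$. The lowest eigenvalue of $H_\phi$ is simple. So if the frequency of $\phi$ is that eigenvalue, then $\phi$ is the unique minimizer up to a phase. A nonnegative minimizer $\phi_M$ exists by compactness. It is positive and has this property.

Suppose that profiles $\phi_i$ of mass $M$ have energies tending to $E_0$. By Lemma~\ref{L:sard}, they converge in $\Sigma$ to $\phi_M$, up to phases. Their frequencies converge, and so do the first two eigenvalues of $H_{\phi_i}$. For large $i$ the frequency of $\phi_i$ is thus the lowest eigenvalue, and $\phi_i$ is a minimizer. Hence $\Lambda(M)\cap(E_0,E_1)=\emptyset$ for some $E_1>E_0$.

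Theorem~\ref{T:cascade} now applies to every solution with mass $M$ and energy in $(E_0,E_1)$. Each $L^2$ limit point along $\cT$ is a profile of mass $M$. By lower semicontinuity its energy is below $E_1$, so it equals $\phi_M$ up to a phase.
\end{proof}

\subsection{Power-law traps}

\begin{proof}[Proof of Theorem~\ref{T:power}]
We check that only finitely many derivatives were used. Suppose $V\lesssim\langle r\rangle^\eps$. Then \eqref{useslow} holds whenever $p<1/(4\eps)$, and hence so does the part of Proposition~\ref{P:ext} concerning $r\in[b+1,b+3]$. Given any $j_0$, we therefore obtain \eqref{cauchy} for $j\leq j_0$, provided $\eps$ is small. Inside the shell, Proposition~\ref{P:ext} is needed only to show that $v\in C^3(\R\times(0,\infty))$. This takes a fixed value of $p$, and so a fixed number of derivatives of $q$.

Let $k\geq m(5)$ be large. In Section~\ref{S:pert}, impose \eqref{cauchy} only for $j\leq j_0$, and define $\mathcal B$ as a subset of $\cQ^k$. It is closed as before. If it has an interior point, then by density it has one in $\cQ$. The proof of Proposition~\ref{P:baire} uses Lemma~\ref{L:interior} only with $p=5$ and $p=4k+6$. It needs the boundary terms only to be $o(K^{-4k-5})$. It therefore goes through if $j_0$ is large in terms of $k$, and this determines $\eps_k$.

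In Lemma~\ref{L:sard}, the kernel of the Hessian consists of solutions of a second-order ODE for a complex function, with one real Lagrange multiplier. Its real dimension is at most five, so Sard's theorem applies for large $k$. The remaining arguments use a fixed number of derivatives of $q$, and no upper bound on $V$ beyond $V\lesssim\langle r\rangle$.
\end{proof}

\end{document}
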